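\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\kk}{\overline K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\ff}{\mathfrak f}
\newcommand{\mus}{\mu^{\mathrm{sym}}}
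\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\length}{length}

\title[Comon's question for multiplication in finite fields]{Algebraic curves and Comon's question for multiplication in finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is an open problem whether the tensor rank of multiplication in $\FF_{q^n}$ over $\FF_q$ can be smaller than its symmetric rank. We prove that the two ranks are equal for every $n$, provided that $q$ exceeds an absolute constant. We also give an exact formula for their common value, as a minimum over algebraic curves. The proof uses Hilbert functions of products of linear subspaces and a refinement of the Alder--Strassen bound.
\end{abstract}

\maketitle

\section{Introduction}

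Multiplication in a finite-dimensional algebra is a tensor of order three. Its rank counts the products needed by a bilinear algorithm \cite{BCS97}. For the extension $\FF_{q^n}/\FF_q$ this rank is denoted $\mu_q(n)$. It is the least $N$ for which there is an identity
\begin{equation}\label{eq:dec}
xy=\sum_{i=1}^N\alpha_i(x)\beta_i(y)\,w_i\qquad (x,y\in\FF_{q^n}),
\end{equation}
with $\FF_q$-linear forms $\alpha_i,\beta_i$ and $w_i\in\FF_{q^n}$. Requiring $\alpha_i=\beta_i$ defines the \emph{symmetric rank} $\mus_q(n)\geq\mu_q(n)$.

Chudnovsky and Chudnovsky \cite{CC88} discovered that interpolation on curves with many points gives short decompositions. Their method was developed by Shparlinski, Tsfasman and Vl\u{a}du\c{t} \cite{STV92}, and later extended to points of higher degree and to multiple points \cite{BR04,CO10,Ra12}. Much less is known in the opposite direction. Winograd \cite{Wi79} and de Groote \cite{dG83} proved that $\mu_q(n)=2n-1$ exactly when $n\leq q/2+1$. Shokrollahi \cite{Sh92} showed that both ranks equal $2n$ for about $\sqrt q$ further values of $n$. Outside these ranges only isolated values are known. Finding exact values is posed as an open problem in the survey \cite{Survey}; see also \cite{CoZu26}.

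The comparison of the two ranks is a version, for the two input factors, of Comon's question on symmetric tensors \cite{CGLM08}.

\begin{question}[{\bf Comon's question for finite fields}]\label{quest}
Is $\mu_q(n)=\mus_q(n)$?
\end{question}

Randriambololona \cite[\S1]{Ra12} observed that the two ranks differ for a commutative nonassociative algebra over $\FF_2$, and that their ratio is at most $2$ in odd characteristic. He also obtained upper bounds for $\mu_q(n)$ under weaker hypotheses than those for $\mus_q(n)$. Ballet, Chaumine and Pieltant \cite[\S1.2]{BCP13} remark that the better asymmetric bounds may point to a negative answer.

\subsection{Results}
We answer Question~\ref{quest} for all extensions of all sufficiently large finite fields. For a curve $X$ over $\FF_q$, call a closed point \emph{small} if its degree is at most $q/2+1$. Let $s_X(m)$ be the largest number of distinct small points whose degrees add up to at most $m$.

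\begin{theo*}[Theorem \ref{thm:main}]
There is an absolute constant $q_0$ such that, for every prime power $q\geq q_0$ and every $n\geq1$,
\[
\mu_q(n)=\mus_q(n)=\min_X\ \bigl\{\,2(2n+g_X-1)-s_X(2n+g_X-1)\,\bigr\}.
\]
The minimum runs over all smooth projective geometrically irreducible curves $X$ over $\FF_q$, and $g_X$ is the genus of $X$.
\end{theo*}

Thus symmetric interpolation on a curve, at small points and doubled rational points, is exactly optimal. The theorem is deduced from a statement with no hypothesis on $q$.

\begin{theo*}[Theorem \ref{thm:near}]
There are absolute constants $\varepsilon>0$ and $n_0$ such that the equalities above hold whenever $n\geq n_0$ and $\mu_q(n)\leq(2+\varepsilon)n$.
\end{theo*}

The formula gives explicit values well beyond the classical range. For instance, the next statement applied to the Hermitian curve reaches $n\sim q^{3/2}/2$.

\begin{theo*}[Corollary \ref{cor:maximal}]
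Let $q\geq q_0$ be a square, and suppose that some curve of genus $g\geq1$ has $q+1+2g\sqrt q$ rational points. Then $\mu_q(n)=\mus_q(n)=2n+g-1$ whenever
\[
q+2+(g-1)(2\sqrt q-1)<2n\leq q+2+g(2\sqrt q-1).
\]
\end{theo*}

We do not compute $q_0$, and we leave Question~\ref{quest} open for $q<q_0$.

\medskip
\noindent{\bf Outline of the proof of Theorem~\ref{thm:main}.}
For large $q$, class field towers give $\mu_q(n)\leq(2+\varepsilon)n$ for all $n$. So we start with a shortest decomposition \eqref{eq:dec}, whose length is close to $2n$.

Its terms, together with the $n$ embeddings of $\FF_{q^n}$ into an algebraic closure, give about $3n$ points with a slowly growing Hilbert function. After a projection, the equations of degree at most three of these points cut out a scheme containing a curve $X$ of genus $o(n)$. The two inputs of \eqref{eq:dec} then become two linear systems on this one curve.

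The linear systems may be different and incomplete, and some terms of \eqref{eq:dec} need not be evaluations at points of $X$. We confine these terms to a divisor of degree $o(n)$. A substitution argument on that divisor shows that $N$ is at least the quantity attached to $X$ in the formula, with no error term. Finally, a theorem of Randriambololona builds on $X$ a symmetric decomposition of at most that length.

Recovering a curve from a small product of linear spaces is the theme of Castelnuovo theory \cite{Ha82}. Related inverse theorems have been studied for function fields \cite{BCZ18,CZ24} and for codes \cite{MZ15,MDS26}. We choose subspaces by minimization, in the spirit of Petridis \cite{Pe12}. The use of low rank Hankel forms in lower bounds goes back to Kaminski and Bshouty \cite{KB89}, and our substitution argument refines that of Alder and Strassen \cite{AS81}.

\medskip
\noindent{\bf Organization of the paper.}
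In \S\ref{sec:prelim} we state the results we quote and fix notation. In \S\ref{sec:products} we prove two lemmas on products of subspaces. The curve is constructed in \S\ref{sec:curve}, and the exact lower bound is proved in \S\ref{sec:lower}. In \S\ref{sec:main} we return from the curve to a symmetric decomposition and deduce the results above.

\section{Preliminaries}\label{sec:prelim}

Let $K=\FF_q$ and $L=\FF_{q^n}$, and let $\kk$ be an algebraic closure of $K$. A \emph{curve over $K$} is smooth, projective and geometrically irreducible. For an effective divisor $D$, we write $\cO_D$ for its finite-dimensional coordinate algebra. For subspaces $U,U'$ of a commutative algebra, $UU'$ is the span of their products.

\begin{theorem}[{\cite{Wi79,dG83}}]\label{thm:wdg}
One has $\mu_q(d)\geq 2d-1$, with equality if and only if $d\leq q/2+1$. In that case $\mus_q(d)=2d-1$ as well.
\end{theorem}

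\begin{theorem}[{\cite[Theorem 5.2(c)]{Ra12}}]\label{thm:ran}
Let $X$ be a curve of genus $g$ over $K$ with $|X(K)|>5g$ and $2g+1\leq q^{(n-1)/2}(q^{1/2}-1)$. Let $\sum_Pu_PP$ be an effective divisor of degree at least $2n+g-1$. Then $\mus_q(n)$ is at most the sum of the symmetric ranks of the $K$-algebras $\cO_{u_PP}$.
\end{theorem}

\begin{definition}[{\bf Cost of a curve}]\label{def:cost}
Let $X$ be a curve of genus $g$ over $K$, and put $m=2n+g-1$. The \emph{cost} of $X$ is $2m-s_X(m)$, with $s_X$ as in the introduction. We denote by $\nu_q(n)$ the least cost of a curve over $K$.
\end{definition}

The cost equals $m+e$, where $e=m-s_X(m)\geq0$. For a set $\cS$ of closed points, let $\deg\cS$ be the sum of their degrees. If $\cS$ realizes $s_X(m)$, then $m-e=|\cS|\leq\deg\cS\leq m$. Hence
\begin{equation}\label{eq:rational}
m-\deg\cS\leq e,\qquad \cS\text{ contains at least }m-2e\text{ rational points}.
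\end{equation}
Also $s_X(j+1)\leq s_X(j)+1$, so $2j-s_X(j)$ increases with $j$.

We use three classical facts over $\kk$.
\begin{itemize}
\item \emph{Hopf's lemma.} Nonzero finite-dimensional subspaces $U,U'$ of a field containing $\kk$ satisfy $\dim UU'\geq\dim U+\dim U'-1$.
\item \emph{Clifford's theorem.} On an integral projective curve, a line bundle $\cL$ with $0\leq\deg\cL<2h^0(\cL)-2$ is nonspecial. The arithmetic genus is then $\deg\cL+1-h^0(\cL)$.
\item A smooth curve of genus $g$, embedded by a complete linear system of degree at least $3g+2$, is cut out by quadrics \cite{Mu70}.
\end{itemize}

\subsection{Notation}\label{sec:notation}
In \S\ref{sec:curve} and \S\ref{sec:lower} we consider an arbitrary sequence of pairs $(q,n)$ with
\[
n\to\infty,\qquad \mu_q(n)/n\to2.
\]
The symbol $o(n)$ refers to this sequence, and statements are made for its sufficiently late terms. Fix a decomposition \eqref{eq:dec} of length $N=\mu_q(n)$, and put $\eta=N-2n+1=o(n)$. By minimality, the forms $\alpha_i\otimes\beta_i$ are linearly independent.

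We use an asymmetric form of the supercodes of \cite{STV92}. Let $\cR=\{1,\dots,N\}$, and let $\cG$ be the set of the $n$ embeddings of $L$ into $\kk$ over $K$. We call their elements \emph{rational} and \emph{conjugate coordinates}, respectively. In the product algebra $\kk^{\cR\sqcup\cG}$, let $A$, $B$, $C$ be the spans of the vectors
\[
\bigl(\alpha_i(x);\sigma(x)\bigr),\qquad \bigl(\beta_i(x);\sigma(x)\bigr),\qquad \bigl(-\Tr(w_ix);\sigma(x)\bigr)\qquad (x\in L),
\]
respectively. Each is a copy of $L\otimes_K\kk$, which gives it a $K$-structure. By \eqref{eq:dec},
\begin{equation}\label{eq:orth}
\sum_j a_jb_jc_j=0\qquad(a\in A,\ b\in B,\ c\in C).
\end{equation}
For a subspace $U$ and a set $T$ of coordinates, let $U(-T)$ consist of the elements of $U$ vanishing on $T$. Put $\rk_U(T)=\dim U-\dim U(-T)$.

\begin{lemma}\label{lem:position}
The following hold.
\begin{enumerate}
\item[(i)] If $U\in\{A,B,C\}$ and $T\subseteq\cR$, then $\rk_U(T)\geq\min\{|T|-\eta,n\}$.
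\item[(ii)] If $U$ is a subspace of $A$, $B$ or $C$ defined over $K$, and $T\subseteq\cG$, then $\rk_U(T)\geq|T|\dim U/n$.
\item[(iii)] One rational coordinate and fewer than $n$ conjugate coordinates are linearly independent on $A$, and also on $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For $x\neq0$ the form $(y,z)\mapsto\Tr(xyz)$ has rank $n$. So a nonzero $K$-rational element of $U$ has at least $n$ nonzero rational coordinates. If $u=\dim U(-T)>0$, the Singleton bound gives $N-|T|\geq n+u-1$, that is, $n-u\geq|T|-\eta$.

(ii) Choose $\dim U$ conjugate coordinates that are independent on $U$. Frobenius permutes $\cG$ cyclically and preserves independence. The translates of the chosen set meet $T$ in $|T|\dim U/n$ elements on average.

(iii) A nonzero linear form on $L$ is $x\mapsto\Tr(\omega x)=\sum_\sigma\sigma(\omega)\sigma(x)$, and all $n$ coefficients $\sigma(\omega)$ are nonzero.
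\end{proof}

\section{Products of linear subspaces}\label{sec:products}

In this section $V$ and $M$ are subspaces of a finite-dimensional commutative $\kk$-algebra $E$. A linear form $\lambda$ on $VM$ gives a bilinear form on $V\times M$. We write $\rk\lambda$ for its rank and $V_\lambda$, $M_\lambda$ for its two kernels.

\begin{definition}[{\bf Exceptional forms}]
A nonzero $\lambda\in(VM)^*$ is \emph{exceptional} if $\dim VM-\dim V_\lambda M_\lambda\geq3\rk\lambda$.
\end{definition}

\begin{lemma}\label{lem:exceptional}
Let $v_0,v_1,v_2\in V$ be general.
\begin{enumerate}
\item[(i)] If $VM\neq v_0M+v_1M+v_2M$, then there is an exceptional form.
\item[(ii)] If $V^2M\neq v_0VM+v_1VM$, then there is an exceptional form of rank at most $\dim VM-\dim(v_0M+v_1M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Lambda_\rho\subseteq(VM)^*$ be the locus of forms of rank $\rho$. Its tangent space at $\lambda$ annihilates $V_\lambda M_\lambda$. So $\Lambda_\rho$ contains an exceptional form if $\rho\geq1$ and $\dim\Lambda_\rho\geq3\rho$.

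(i) For some $\rho\geq1$, a general triple lies in $V_\lambda$ for some $\lambda\in\Lambda_\rho$. For fixed $\lambda$ this imposes $3\rho$ conditions on the triple. Hence $\dim\Lambda_\rho\geq3\rho$.

(ii) Take a nonzero $\theta\in(V^2M)^*$ annihilating $v_0VM+v_1VM$. Let $U\subseteq(VM)^*$ be the image of the map $v\mapsto\theta(v\,\cdot\,)$ on $V$, and let $r=\dim U\geq1$. For each $\lambda\in U$, the space $V_\lambda$ contains the kernel of this map, which has codimension $r$ and contains $v_0,v_1$. So the rank $\rho$ of a general element of $U$ satisfies
\[
1\leq\rho\leq r\leq\dim VM-\dim(v_0M+v_1M).
\]
Fix a value of $\rho$ that occurs for a dense set of pairs $(v_0,v_1)$. The incidence variety $\{(\lambda,v_0,v_1):\lambda\in\Lambda_\rho,\ v_0,v_1\in V_\lambda\}$ has dimension $\dim\Lambda_\rho+2(\dim V-\rho)$. Its fibres over that dense set have dimension at least $\rho$. Hence $\dim\Lambda_\rho\geq3\rho$.
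\end{proof}

\begin{definition}[{\bf The scheme $\Sigma$ and the sheaf $\cM$}]\label{def:sheaf}
Let $S=\Sym V$. Let $\mathfrak a\subseteq S$ be generated by the kernels of the maps $S_j\to E$ for $j\leq3$, and put $\Sigma=\Proj S/\mathfrak a$. Let $\widehat M$ be the quotient of $S\otimes M$ by the submodule generated by the kernels of the maps $S_j\otimes M\to E$ for $j\leq3$. We denote by $\cM$ the associated sheaf on $\Sigma$. For $M=\kk\cdot1$ it is $\cO_\Sigma$.
\end{definition}

\begin{lemma}\label{lem:sheaf}
Suppose that $V^3=v_0V^2+v_1V^2$, where $v_0,v_1\in V$ are linearly independent and $v_0$ is a unit of $E$. Then, for all $j\geq5$,
\[
h^0(\cM(j))\leq\dim V^2M+(j-2)(\dim V^2M-\dim VM).
\]
\end{lemma}
\begin{proof}
Let $H_i$ be the Koszul homology of $v_0,v_1$ on $\widehat M$. It is a graded module over the polynomial ring $S'=S/(v_0,v_1)$. It is annihilated by $\mathfrak a$, and therefore by $S'_3$. In particular $H_0$ vanishes in degrees above $2$. So $v_1$ maps $(\widehat M/v_0\widehat M)_j$ onto $(\widehat M/v_0\widehat M)_{j+1}$ for $j\geq2$. For $j=2$ this space has dimension $\dim V^2M-\dim VM$. Thus $\dim\widehat M_j$ satisfies the stated bound. It remains to prove that $\widehat M_j\to H^0(\cM(j))$ is onto for $j\geq5$.

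The change of rings spectral sequence gives an exact sequence
\[
\Tor_2^{S'}(H_0,\kk)\longrightarrow H_1\otimes_{S'}\kk\longrightarrow\Tor_1^S(\widehat M,\kk).
\]
The outer terms vanish in degrees above $4$ and $3$, respectively. So $H_1$ is generated in degrees at most $4$, and vanishes in degrees above $6$. As a module over $\kk[v_0,v_1]$, therefore, $\widehat M$ has generators of degree at most $2$ and relations of degree at most $6$. Its truncation $\widehat M_{\geq5}$ is then presented by a matrix of linear forms.

By Kronecker's normal form for pencils, this truncation is the direct sum of a module of finite length and a module presented by an injective linear matrix. For the finite map $\pi=(v_0:v_1)\colon\Sigma\to\PP^1$ we obtain an exact sequence
\[
0\to\cO_{\PP^1}(-6)^a\to\cO_{\PP^1}(-5)^b\to\pi_*\cM\to0.
\]
Surjectivity follows, since $H^1(\cO_{\PP^1}(j-6))=0$ for $j\geq5$.
\end{proof}

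\section{A curve attached to a decomposition}\label{sec:curve}

We keep the notation of \S\ref{sec:notation}. Put $k=\lfloor n/100\rfloor$. Choose a set $Z$ of $n-k$ rational coordinates that are independent on $C$, and let $V_0=C(-Z)$. This space has dimension $k$ and is defined over $K$.

Let $R=\cR\setminus Z$, so that $|R|=n+k+\eta-1$. We regard $A$, $B$ and $V_0$ as subspaces of $E=\kk^{R\sqcup\cG}$. By \eqref{eq:orth}, $V_0A$ is orthogonal to $B$ and $V_0B$ is orthogonal to $A$. Therefore
\begin{equation}\label{eq:VA}
\dim V_0A\leq n+k+\eta,\qquad\dim V_0B\leq n+k+\eta.
\end{equation}
By Lemma~\ref{lem:position}, a nonzero element of $V_0$ has fewer than $k+\eta$ zeros in $R$. A nonzero element of $A$ or $B$ has fewer than $n+\eta$. Moreover, if $V\subseteq V_0$ has codimension $c$, then
\begin{equation}\label{eq:rankV}
\rk_V(T)\geq\min\{|T|-\eta,k\}-c\quad(T\subseteq R),\qquad \rk_V(T)\geq|T|k/n-c\quad(T\subseteq\cG).
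\end{equation}
Suppose that $c=o(n)$. Then a set of coordinates of rank $o(n)$ on $V$ has size $o(n)$. In particular, a general element of $V$ has $o(n)$ zeros, so multiplication by it is injective on $A$ and $B$. The same holds for a product of two general elements.

\begin{lemma}\label{lem:lowerproducts}
Let $0\neq V\subseteq V_0$.
\begin{enumerate}
\item[(i)] If $M$ is a subspace of $A$ or $B$ with $\dim M\geq n/2$, then general $v_0,v_1\in V$ satisfy $\dim(v_0M+v_1M)\geq\dim V+\dim M-\eta-1$.
\item[(ii)] If $R'\subseteq R$ and $|R'|\geq n/2$, then $\rk_{V^2}(R')\geq2\dim V-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Choose greedily a set $T\subseteq R$ of size $\dim V-1$ that is independent on both $V$ and $M$. This is possible because, at each step, $V$ excludes fewer than $k+\eta$ coordinates and $M$ excludes at most $k+n/2+\eta$.

Take $v_0\neq0$ vanishing on $T$, and $v_1$ with no zero on $T$. As $v_0$ has at least $n$ nonzero coordinates in $R$, we have $\dim v_0M\geq\dim M-\eta$. The space $v_0M$ vanishes on $T$, while $v_1M$ maps onto $\kk^T$. This proves the inequality for one pair, and hence for a general pair.

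(ii) Restrict to $R'$ and repeat the argument with $M=V$, taking any $T\subseteq R'$ of size $\dim V-1$ that is independent on $V$. Now multiplication by $v_0$ is injective, since $2(k+\eta)<|R'|$.
\end{proof}

\begin{proposition}\label{prop:V}
There is a subspace $V\subseteq V_0$ of codimension $o(n)$ such that $V^3=v_0V^2+v_1V^2$ for general $v_0,v_1\in V$, and
\[
\dim V^2\leq2k+o(n),\qquad \dim V^2A,\ \dim V^2B\leq n+2k+o(n).
\]
\end{proposition}
\begin{proof}
\emph{Step 1.} Among the pairs $0\neq V_1\subseteq V_0$, $M\subseteq A$ with $\dim M\geq n/2$, choose one minimizing
\[
\dim V_1M-\tfrac54(\dim V_1+\dim M).
\]
Let $c$ be the sum of the two codimensions. Compare with the pair $(V_0,A)$, using \eqref{eq:VA} and Lemma~\ref{lem:lowerproducts}(i). This gives $c\leq8\eta+4$.

There is no exceptional form of rank $o(n)$ on $V_1M$, since passing to its kernels would lower the minimum. Lemmas~\ref{lem:exceptional}(ii) and \ref{lem:lowerproducts}(i) now give $V_1^2M=v_0V_1M+v_1V_1M$ for general $v_0,v_1\in V_1$. Both summands contain $v_0v_1M$, which has dimension $n-o(n)$. Writing $W=V_1^2$, we get
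\begin{equation}\label{eq:WM}
\dim WM\leq n+2k+o(n).
\end{equation}

\emph{Step 2.} We prove that $\dim W\leq2k+o(n)$. First we claim that
\begin{equation}\label{eq:WT}
\rk_W(\cG\cup T)\leq2k+o(n)\qquad\text{for }T\subseteq R,\ |T|\leq k.
\end{equation}
Put $\ell=\lceil\sqrt{n(\eta+1)}\rceil$, so that $\ell=o(n)$ and $c=o(\ell)$. Choose $T'\subseteq R\setminus T$ of size $n-\ell$ and independent on $A$. The space $A(-T')$ is defined over $K$ and has dimension $\ell$, and $M(-T')$ has codimension at most $c$ in it.

Let $a\in M(-T')$ be general. By Lemma~\ref{lem:position}(ii), it has at most $cn/\ell=o(n)$ zeros in $\cG$. It has fewer than $\ell+\eta$ zeros in $R\setminus T'$. Since $v_0v_1M\subseteq WM$, we have $\rk_{WM}(T')\geq n-o(n)$. But $Wa$ vanishes on $T'$, so $\dim Wa\leq2k+o(n)$ by \eqref{eq:WM}. This proves \eqref{eq:WT}.

Let $W_0=W(-\cG)$, and let $R_0\subseteq R$ be its support. As $\rk_{WM}(\cG)\geq n-o(n)$, we have $\dim W_0M\leq2k+o(n)$. Multiplying $M$ by a general element of $W_0$ gives $\rk_M(R_0)\leq2k+o(n)$. Hence $|R_0|\leq3k$. By Lemma~\ref{lem:lowerproducts}(ii),
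\[
\rk_W(\cG)=\dim W/W_0\geq\rk_W(R\setminus R_0)\geq2k-o(n).
\]
Comparing with \eqref{eq:WT}, we find $\rk_{W_0}(T)=o(n)$ whenever $|T|\leq k$. Three such sets cover $R_0$. So $\dim W_0=o(n)$, and $\dim W\leq2k+o(n)$.

\emph{Step 3.} Choose $0\neq V\subseteq V_1$ minimizing $\dim V^2-\frac52\dim V$. By Step 2 and Lemma~\ref{lem:lowerproducts}(ii), it has codimension $o(n)$. Suppose that $\lambda$ is an exceptional form for the pair $(V,V)$. Its two kernels coincide, and they are nonzero because $3\rk\lambda\leq\dim V^2\leq2k+o(n)$. Passing to this kernel contradicts minimality. So Lemma~\ref{lem:exceptional} gives, for general $v_0,v_1,v_2\in V$,
\[
V^3=v_0V^2+v_1V^2,\qquad V^2=v_0V+v_1V+v_2V.
\]
Consequently $V^2A=v_0VA+v_1VA+v_2VA$. The sum of the first two terms has dimension at most $n+2k+o(n)$, as in Step 1. It contains $v_2(v_0A+v_1A)$, which has codimension $o(n)$ in $v_2VA$ by Lemma~\ref{lem:lowerproducts}(i). This bounds $\dim V^2A$. The same argument applies to $B$.
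\end{proof}

Fix such a $V$ and delete the $o(n)$ coordinates on which it vanishes identically. A general element of $V$ is now a unit. Let $\Sigma$ be the scheme of Definition~\ref{def:sheaf}, and let $\cA$ be the sheaf obtained from $M=A$. Lemma~\ref{lem:lowerproducts}(i) gives $\dim VA\geq n+k-o(n)$. So Lemma~\ref{lem:sheaf} yields
\begin{equation}\label{eq:h0}
h^0(\cO_\Sigma(j))\leq j(k+o(n)),\qquad h^0(\cA(j))\leq n+j(k+o(n))\qquad(j\geq5),
\end{equation}
where the terms $o(n)$ do not depend on $j$.

Each coordinate $i$ defines a point $p_i\in\Sigma$, and $a\mapsto a_i$ factors through the fibre of $\cA$ at $p_i$. We measure linear spans by their vector space dimension, so the points $p_i$ with $i\in T$ span a space of dimension $\rk_V(T)$.

If there are $c\leq k/2$ repetitions among the $p_i$ with $i\in R$, then some $T\subseteq R$ of size at most $2c$ has rank at most $|T|-c$. By \eqref{eq:rankV} there are thus only $o(n)$ repetitions. We ignore $o(n)$ further rational coordinates, so that the remaining ones give distinct points.

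\begin{proposition}\label{prop:component}
The scheme $\Sigma$ has a one-dimensional irreducible component $X_0$ along which it is generically reduced. This component is nondegenerate, and has degree $k+o(n)$ and arithmetic genus $o(n)$. Let $X^\circ$ be the set of smooth points of $X_0$ that lie on no other component. Then $p_i\in X^\circ$ for all but $o(n)$ coordinates.
\end{proposition}
\begin{proof}
By \eqref{eq:h0}, $\Sigma$ has dimension at most one and at most $5k+o(n)$ isolated points. Its curves have total degree at most $k+o(n)$, counted with multiplicity. So at least $n-5k$ rational coordinates lie on curves. Assign each of them to one curve containing it.

Order the curves by decreasing ratio of assigned coordinates to degree. Every initial segment then has ratio at least $50$. Take the shortest initial segment with at least $k$ assigned coordinates, and call its last curve $X_0$. By \eqref{eq:rankV}, the span of this segment has dimension $k-o(n)$.

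An integral curve of degree $d$ spans a space of dimension at most $d+1\leq2d$. The curves before $X_0$ have total degree at most $k/50$, so $\deg X_0\geq0.9k$. Hence all curves other than $X_0$ together span a space of dimension at most $0.22k$, and contain fewer than $k$ rational coordinates. So $X_0$ contains at least $n-6k$ of them, and is nondegenerate.

It follows that $\deg X_0\geq\dim V-1=k-o(n)$. Thus $X_0$ has multiplicity one and the other curves have total degree $o(n)$. By Clifford's theorem $X_0$ has arithmetic genus $o(n)$, and therefore $o(n)$ singular points. By Hopf's lemma, quintic forms restrict to a space of dimension at least $5k-o(n)$ on $X_0$. So \eqref{eq:h0} leaves room for only $o(n)$ isolated points. Altogether, the set $\Sigma\setminus X^\circ$ spans a space of dimension $o(n)$. The last assertion follows from \eqref{eq:rankV}.
\end{proof}

Let $\widetilde X$ be the normalization of $X_0$, and let $F$ be its function field.

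\begin{proposition}\label{prop:lift}
There are line bundles $\cL_1,\cL_2$ on $\widetilde X$ of degree $n+o(n)$, and embeddings $A\hookrightarrow H^0(\cL_1)$, $B\hookrightarrow H^0(\cL_2)$ as base point free systems, with the following property. Apart from $o(n)$ coordinates, the $p_i$ are distinct points of $X^\circ$, and the $i$-th coordinate on $A$ and on $B$ is evaluation at $p_i$ in suitable trivializations.
\end{proposition}
\begin{proof}
Let $\cT\subseteq\cA$ be the largest subsheaf of finite length. On $X^\circ$ the quotient $\cA/\cT$ is a locally free $\cO_{X_0}$-module, say of rank $\rho$. Let $I_j$ be the image of $\widehat A_j$ in the generic fibre $F^\rho$. By \eqref{eq:h0},
\begin{equation}\label{eq:torsion}
\length\cT+\dim I_j\leq n+j(k+o(n))\qquad(j\geq5).
\end{equation}
The conjugate coordinates do not all give the same point. So, by Lemma~\ref{lem:position}(iii), the number of coordinates over a point is at most the dimension of the fibre of $\cA$ there. If $\rho=0$, this gives $\length\cT\geq2n-o(n)$, contrary to \eqref{eq:torsion} with $j=5$. On the other hand, Hopf's lemma gives $\dim I_j\geq\rho j(k-o(n))$. Taking $j=300$ in \eqref{eq:torsion}, we conclude that $\rho=1$.

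We obtain a linear map $A\to F$, say of rank $r\geq1$. Its image generates a line bundle $\cL_1$ on $\widetilde X$, which agrees with $\cA$ on $X^\circ$ outside the support of $\cT$. Over each point of this open set there is at most one coordinate, and it is given by evaluation.

Hopf's lemma gives $\dim I_5\geq r+5k-o(n)$, so $\length\cT\leq n-r+o(n)$. Hence at least $k+r-o(n)$ rational coordinates are evaluations. Their rank on $A$ is at most $r$. Lemma~\ref{lem:position}(i) gives $r\geq\min\{k+r-o(n),n\}$, which forces $r=n$. Thus $A$ embeds and $\length\cT=o(n)$. By \eqref{eq:rankV}, only $o(n)$ coordinates lie over the support of $\cT$.

It remains to bound the degree. Take $a,a'\in A$ with no common zero as sections of $\cL_1$, and put $j=300$. The images of $S_ja$ and $S_ja'$ in $I_j$ each have dimension at least $jk-o(n)$. By \eqref{eq:torsion}, they meet in dimension at least $jk-n-o(n)>0$. Their intersection lies in $aa'H^0(\cL_1^{-1}(j))$. Therefore
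\[
j\deg X_0-\deg\cL_1+1\geq jk-n-o(n),
\]
and $\deg\cL_1\leq n+o(n)$. Since $h^0(\cL_1)\geq n$, the degree is $n+o(n)$. The same proof applies to $B$.
\end{proof}

\begin{theorem}\label{thm:curve}
There are a curve $X$ over $K$ of genus $o(n)$, nonspecial line bundles $\cL_1,\cL_2$ on $X$ of degree $n+o(n)$, and base point free $K$-linear embeddings $\iota_j\colon L\hookrightarrow H^0(\cL_j)$, with the following property. For every $\lambda\in H^0(\cL_1\otimes\cL_2)^*$, the bilinear form $\lambda(\iota_1(x)\iota_2(y))$ is a linear combination of the forms $\alpha_i\otimes\beta_i$.
\end{theorem}
\begin{proof}
Let $\cN$ be the kernel of $A\otimes B\to H^0(\widetilde X,\cL_1\otimes\cL_2)$. Proposition~\ref{prop:lift} provides $2n+k-o(n)$ coordinates that are evaluations at distinct points; call them good. The bundle $\cL_1\otimes\cL_2$ has degree $2n+o(n)$. So $\cN$ is the common kernel of any set of at least $2n+k/2$ good coordinates. We can choose such a set whose Frobenius image is also good. Hence $\cN$ is defined over $K$. Moreover, a tensor annihilated by all $\alpha_i\otimes\beta_i$ is annihilated by the conjugate coordinates, by \eqref{eq:dec}. It therefore lies in $\cN$.

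Let $\Gamma\subseteq\PP(A^*)\times\PP(B^*)$ be the image of $\widetilde X$. We claim that $\Gamma$ equals its Frobenius conjugate $\Gamma'$. View $A$ and $B$ as subspaces of $F$. The curve $\Gamma'$ gives embeddings $a\mapsto a'$ and $b\mapsto b'$ of $A$ and $B$ into its function field $F'$, with the same space $\cN$ of bilinear relations.

Let $x\in F$ have degree at most $n/10$. Since $A$ has codimension $o(n)$ in $H^0(\cL_1)$, the space $A_x=\{a\in A:xa\in A\}$ has codimension at most $n/10+o(n)$ in $A$. The same holds for $B_x$. For nonzero $a\in A_x$ and $b\in B_x$ we have $(xa)'b'=a'(xb)'$. So
\[
\chi(x)=(xa)'/a'
\]
does not depend on $a$. Any three of the spaces $A_x$ have a nonzero intersection. It follows that $\chi$ is $\kk$-linear and multiplicative, as long as all functions involved have degree at most $n/10$.

Let $D_0$ be an effective divisor on $\widetilde X$ of degree $\lfloor n/20\rfloor$. On $H^0(D_0)$ the map $\chi$ is injective and preserves quadratic relations. Since quadrics cut out $\widetilde X$ in the embedding by $|D_0|$, we obtain a field embedding $\varphi\colon F\to F'$ with $\varphi(y/z)=\chi(y)/\chi(z)$ for nonzero $y,z\in H^0(D_0)$. Every nonzero function of degree at most $n/30$ is such a quotient, so $\varphi=\chi$ on these functions.

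If two nonzero sections in $A$ have $n-2$ common zeros, counted with multiplicity, their quotient has degree $o(n)$. So they have the same value of $a'/\varphi(a)$. Every effective divisor of degree $n-1$ is contained in the zero divisor of a nonzero section in $A$. Any two such divisors are connected by changing one point at a time. Hence $a'/\varphi(a)$ is independent of $a$. The same holds for $B$, and so $\Gamma'=\Gamma$.

Thus $\Gamma$ descends to $K$. Let $X$ be its normalization, with the two linear systems given by the projections. They have dimension $n$ and degree $n+o(n)$. By Clifford's theorem they are nonspecial and $X$ has genus $o(n)$. The last assertion is dual to the last sentence of the first paragraph.
\end{proof}

\section{An exact lower bound}\label{sec:lower}

Let $X$, $\cL_1$, $\cL_2$ be as in Theorem~\ref{thm:curve}, and let $g$ be the genus of $X$. Put
\[
H=H^0(\cL_1\otimes\cL_2),\qquad t=h^0(\cL_1)+h^0(\cL_2)-2n=o(n).
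\]
By Riemann--Roch, $\dim H=2n+g-1+t$.

\begin{definition}[{\bf Supports}]
A subspace $U\subseteq H^*$ is \emph{supported on} an effective divisor $D$ if it annihilates $H^0(\cL_1\otimes\cL_2(-D))$. The \emph{rank} of $\lambda\in H^*$ is its rank as a bilinear form on $H^0(\cL_1)\times H^0(\cL_2)$.
\end{definition}

The next lemma is a version of the determinantal description of secant varieties of curves \cite{EKS88,Rav94}. We include a proof valid in every characteristic.

\begin{lemma}\label{lem:hankel}
Suppose that every element of $U\otimes\kk$ has rank at most $r\leq n/4$. Among the effective divisors of degree at most $n/2$ on which $U$ is supported, there is a smallest one. It is defined over $K$ and has degree at most $r$.
\end{lemma}
\begin{proof}
We work over $\kk$. By Serre duality, an element $\lambda\in U$ of rank $\rho$ defines an extension
\[
0\to\omega_X\otimes\cL_2^{-1}\to\cE\to\cL_1\to0.
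\]
The space $H^0(\cE)$ is the kernel of the bilinear form $\lambda$ in $H^0(\cL_1)$, so $h^0(\cE)\geq3n/4$. Two generically independent sections would give $h^0(\cE)\leq\deg\cE+2=o(n)$. So all sections lie in a line subbundle, which maps isomorphically onto $\cL_1(-D_\lambda)$ for an effective divisor $D_\lambda$. The extension splits over $\cL_1(-D_\lambda)$, which means that $\lambda$ is supported on $D_\lambda$.

We have $h^0(\cL_1(-D_\lambda))=h^0(\cL_1)-\rho>g$. So this bundle is nonspecial and $\deg D_\lambda=\rho$. If $\lambda$ is supported on $D$ and $\deg D\leq n/2$, then $H^0(\cL_1(-D))\subseteq H^0(\cL_1(-D_\lambda))$. As $\cL_1(-D)$ is base point free, $D_\lambda\leq D$.

Now choose $\lambda\in U$ of maximal rank. Given $\lambda'\in U$, let $D=\max(D_\lambda,D_{\lambda'})$. After trivializing along $D$, both are linear forms on $\cO_D$, and no nonzero ideal is annihilated by both. There are finitely many minimal ideals, so a general combination annihilates none. It has rank $\deg D$, because both spaces $H^0(\cL_j)$ map onto $\cO_D$. Hence $D=D_\lambda$, and $D_\lambda$ is the required divisor. Being unique, it is defined over $K$.
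\end{proof}

For $H_1=H_2=\cO_D$ and $U=\cO_D^*$, the following lemma strengthens the Alder--Strassen bound \cite{AS81} for $\cO_D$, in that only small points are subtracted.

\begin{lemma}\label{lem:AS}
Let $D$ be an effective divisor on a curve over $K$. Let $H_1,H_2\subseteq\cO_D$ be subspaces, each generating the unit ideal, and let $U\subseteq\cO_D^*$ be a subspace. Let $J$ be the tensor rank of the form $(a,b,u)\mapsto u(ab)$ on $H_1\times H_2\times U$, and put
\[
\Phi=\dim H_1+\dim H_2+\dim U-2\deg D.
\]
Then there are an integer $m\geq\Phi$ and a set $\cS$ of small points of $D$ such that $\deg\cS\leq m$ and $J\geq2m-|\cS|$.
\end{lemma}
\begin{proof}
We use induction on $\deg D$. For $D=0$ take $m=0$ and $\cS=\emptyset$. Otherwise let $P$ be a point of $D$, of degree $d$, and let $\ff$ be the kernel of $\cO_D\to\cO_{D-P}$. Put
\[
Y_j=H_j\cap\ff,\qquad y_j=\dim Y_j,\qquad z=\dim U|_\ff.
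\]
These dimensions are at most $d$. Replace $D$ by $D-P$, each $H_j$ by its image, and $U$ by $U\cap\ff^\perp$. This lowers $\Phi$ by
\[
\kappa=y_1+y_2+z-2d\leq\min\{y_1,y_2,z\}.
\]
Let $J'\leq J$ be the new rank, and let $m',\cS'$ be given by induction. If $\kappa\leq0$, these work for $D$ too. So assume $\kappa>0$.

Take a shortest decomposition $u(ab)=\sum_{i=1}^J\phi_i(a)\psi_i(b)\xi_i(u)$. Call a pair of disjoint index sets $I_1,I_2$ \emph{admissible} if the $\phi_i$ with $i\in I_1$ are independent on $Y_1$, and the $\psi_i$ with $i\in I_2$ are independent on $Y_2$. Their common kernels then map onto $H_1/Y_1$ and $H_2/Y_2$, respectively. Restricting to these kernels gives
\[
J'\leq J-|I_1|-|I_2|.
\]
If some admissible pair has total size at least $2\kappa$, we finish with $m=m'+\kappa$ and $\cS=\cS'$.

\emph{Case 1: $P$ is a multiple point of $D$.} Then $\ff^2=0$. Choose $b\in H_2$ not vanishing at $P$. The pairing $(a,u)\mapsto u(ab)$ on $Y_1\times U$ has rank at least $y_1+z-d\geq\kappa$. So $Y_1$ has a subspace $Y_1'$ of dimension $\kappa$ on which the $\phi_i$ have no common kernel. Choose $Y_2'\subseteq Y_2$ in the same way. Let $I_1$ index a basis of the dual of $Y_1'$ among the $\phi_i$.

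Suppose that a nonzero $b\in Y_2'$ is annihilated by all $\psi_i$ with $i\notin I_1$. Then $\psi_l(b)\neq0$ for some $l\in I_1$. Choose $a\in Y_1'$ with $\phi_i(a)=\delta_{il}$ for $i\in I_1$. We get $0=u(ab)=\psi_l(b)\xi_l(u)$ for all $u$, which contradicts minimality. So we can choose $I_2$ of size $\kappa$ outside $I_1$.

\emph{Case 2: $P$ is a simple point of $D$.} Then $\ff$ is a direct factor of $\cO_D$, isomorphic to $\FF_{q^d}$. For nonzero $a\in Y_1$, the pairing $(b,u)\mapsto u(ab)$ on $Y_2\times U$ has rank at least $y_2+z-d=\kappa+d-y_1>0$. So the $\phi_i$ span $Y_1^*$. Let $I_1$ index $y_1-1$ independent ones, and take $a\neq0$ in their common kernel in $Y_1$. The same pairing shows that the $\psi_i$ with $i\notin I_1$ have rank at least $\kappa+d-y_1$ on $Y_2$. We obtain an admissible pair of total size $\kappa+d-1$.

This suffices if $\kappa<d$. If $\kappa=d$ and $P$ is small, take $m=m'+d$ and $\cS=\cS'\cup\{P\}$.

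Finally, let $\kappa=d$ with $P$ not small. Then $Y_1=Y_2=\ff$ and $U$ maps onto $\ff^*$. Suppose that no admissible pair has total size $2d$. By the matroid union theorem \cite{Ox11}, there is an index set $T$ with
\[
|T|+(d-f_1)+(d-f_2)\leq2d-1.
\]
Here $f_1$ and $f_2$ are the dimensions of the common kernels $\ff_1,\ff_2\subseteq\ff$ of the $\phi_i$ and of the $\psi_i$ with $i\notin T$. Thus $|T|\leq f_1+f_2-1$, and by symmetry we may assume $f_1>0$.

Each nonzero $a\in\ff_1$ has $\phi_i(a)\neq0$ for at least $d$ indices, all in $T$. The Singleton bound gives $|T|\geq f_1+d-1$, so $f_2=d$. By the same argument $f_1=d$. Hence the terms indexed by $T$ compute multiplication in $\ff$, and $|T|\leq2d-1$. This contradicts Theorem~\ref{thm:wdg}.
\end{proof}

\begin{theorem}\label{thm:lower}
The cost of $X$ is at most $N$. In particular, $\nu_q(n)\leq\mu_q(n)$ for all sufficiently late terms of the sequence in \S\ref{sec:notation}.
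\end{theorem}
\begin{proof}
By Theorem~\ref{thm:curve}, each $\lambda\in H^*$ restricts on $L\times L$ to a unique combination $\sum_i\lambda_i\,\alpha_i\otimes\beta_i$. The map $\lambda\mapsto(\lambda_i)\in K^N$ has rank at least $2n-1$, by Hopf's lemma. So there is a set $I_0\subseteq\cR$ of size at most $\eta$ such that the forms $\lambda\mapsto\lambda_i$ with $i\notin I_0$ are independent. For $I\supseteq I_0$ put
\[
U_I=\{\lambda\in H^*:\lambda_i=0\text{ for }i\notin I\}.
\]
Then
\begin{equation}\label{eq:UI}
\dim U_I=2n+g-1+t-(N-|I|).
\end{equation}
The elements of $U_I\otimes\kk$ have rank at most $|I|+t$. For $|I|\leq n/5$, let $D_I$ be the divisor given by Lemma~\ref{lem:hankel}. It increases with $I$, and $\dim U_I\leq\deg D_I\leq|I|+t$. By \eqref{eq:UI},
\[
0\leq\deg D_I-\dim U_I\leq\eta.
\]

Starting from $I_0$, add an index whenever doing so raises $\deg D_I$ by at least two. Each step raises $\deg D_I-\dim U_I$, so we stop at a set $I_1$ of size at most $2\eta$. For each $i\notin I_1$, the divisor $D_{I_1\cup\{i\}}$ is either $D_{I_1}$ or $D_{I_1}+P_i$, with $P_i$ a rational point.

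The spaces $U_{I_1\cup\{i\}}$ span $H^*$. So $H^*$ is supported on the sum of $D_{I_1}$ and the distinct points $P_i$. This divisor therefore has degree at least $\dim H\geq N-\eta$, and there are $N-o(n)$ distinct points $P_i$. Consequently, for all but $o(n)$ indices $i$, the point $P_i$ is defined, lies outside $D_{I_1}$, and differs from every other $P_j$.

Let $I\supseteq I_1$ be the set of the remaining indices. Let $D$ be the sum of $D_{I_1}$ and the distinct points $P_i$ with $i\in I\setminus I_1$. Then $U_I$ is supported on $D$, and $\deg D=o(n)$. The $N-|I|$ points $P_i$ with $i\notin I$ are distinct rational points outside $D$.

Trivialize $\cL_1$ and $\cL_2$ along $D$, and let $H_j\subseteq\cO_D$ be the image of $\iota_j(L)$. Each $H_j$ generates the unit ideal, and their codimensions add up to at most $t$. The form $u(ab)$ on $H_1\times H_2\times U_I$ has tensor rank at most $|I|$, by the definition of $U_I$. Lemma~\ref{lem:AS} gives an integer $m'\geq\dim U_I-t$ and a set $\cS'$ of small points of $D$ with $\deg\cS'\leq m'$ and $|I|\geq2m'-|\cS'|$.

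Put $m=m'+N-|I|$ and $\cS=\cS'\cup\{P_i:i\notin I\}$. Then $\deg\cS\leq m$, and
\[
N\geq2m-|\cS|\geq2m-s_X(m).
\]
By \eqref{eq:UI}, $m\geq2n+g-1$. The theorem follows because $2j-s_X(j)$ increases with $j$.
\end{proof}

\section{A symmetric decomposition attached to a curve}\label{sec:main}

\begin{proposition}\label{prop:upper}
If $n\geq100$ and $\nu_q(n)\leq2n+n/10$, then $\mus_q(n)\leq\nu_q(n)$.
\end{proposition}
\begin{proof}
Let $X$ be a curve of least cost, with $g,m,e,\cS$ as in \eqref{eq:rational}. Then $g+e\leq n/10+1$. So $\cS$ contains more than $\max\{5g,e\}$ rational points, and $X$ satisfies the hypotheses of Theorem~\ref{thm:ran}.

Take the sum of the points of $\cS$, and double $m-\deg\cS\leq e$ of its rational points. The resulting divisor has degree $m$. A simple small point $P$ contributes $2\deg P-1$, by Theorem~\ref{thm:wdg}. A doubled rational point contributes at most $3$, through the products $a_0b_0$, $a_1b_1$ and $(a_0+a_1)(b_0+b_1)$. Hence
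\[
\mus_q(n)\leq(2\deg\cS-|\cS|)+2(m-\deg\cS)=2m-|\cS|=\nu_q(n).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:near}
There are absolute constants $\varepsilon>0$ and $n_0$ such that $\mu_q(n)=\mus_q(n)=\nu_q(n)$ whenever $n\geq n_0$ and $\mu_q(n)\leq(2+\varepsilon)n$.
\end{theorem}
\begin{proof}
Otherwise there is a sequence of counterexamples with $n\to\infty$ and $\mu_q(n)/n\to2$. For its late terms, Theorem~\ref{thm:lower} and Proposition~\ref{prop:upper} give
\[
\nu_q(n)\leq\mu_q(n)\leq\mus_q(n)\leq\nu_q(n),
\]
a contradiction.
\end{proof}

To apply this to every $n$, we need curves with many points in every size. The construction below is Serre's; see \cite[Appendix]{EHKPWZ}. We recall it to check the uniformity in $n$.

\begin{lemma}\label{lem:serre}
Let $\varepsilon>0$. For all sufficiently large $q$ and all $n>q/2$, there is a curve over $\FF_q$ with at least $3n$ rational points and genus at most $\varepsilon n$.
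\end{lemma}
\begin{proof}
We use the following form of the Golod--Shafarevich criterion \cite[Appendix]{EHKPWZ}. Suppose that a curve has an unramified cover with group $(\ZZ/2)^\rho$, in which a nonempty set $T$ of rational points splits completely. If $|T|\leq\rho^2/4-\rho$, then the maximal unramified pro-$2$ extension in which $T$ splits completely is infinite.

Fix $r\geq10$ such that $s=\lfloor r^2/20\rfloor$ satisfies $3r/s\leq\varepsilon$. Let $q\geq2^rs+r$. For $1\leq i\leq r$, consider the double covers of the line
\[
y_i^2=c_if_i(x)\quad(q\text{ odd}),\qquad y_i^2+y_i=c_i+\frac1{x-a_i}\quad(q\text{ even}).
\]
Here the $f_i$ are distinct monic irreducible quadratics, and the $a_i\in\FF_q$ are distinct. By the pigeonhole principle, some $s$ unramified rational points of the affine line have the same splitting behaviour in all $r$ covers. Adjust the constants $c_i$ so that these points split in every cover.

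Let $Y$ be the double cover generated by $\prod y_i$ in the odd case and by $\sum y_i$ in the even case. It has genus $r-1$. The $r$ covers have disjoint branch loci, and $Y$ is branched over all of them. So their compositum is unramified over $Y$, with group $(\ZZ/2)^{r-1}$. It splits $2s$ rational points of $Y$ completely, and the criterion applies.

An infinite pro-$2$ group has open subgroups of every index $2^j$. We thus get curves with at least $2^{j+1}s$ rational points and genus at most $2^jr$. For the least $j$ with $2^{j+1}s\geq3n$, the genus is at most $3nr/s\leq\varepsilon n$.
\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $q_0$ such that $\mu_q(n)=\mus_q(n)=\nu_q(n)$ for every prime power $q\geq q_0$ and every $n\geq1$.
\end{theorem}
\begin{proof}
If $n\leq q/2+1$, then $\PP^1$ has cost $2n-1$, and no curve has smaller cost. So the statement follows from Theorem~\ref{thm:wdg}.

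Let $n>q/2+1$. Take $\varepsilon\leq1/10$ and $n_0\geq100$ as in Theorem~\ref{thm:near}. For $q$ large we have $n\geq n_0$, and the curve of Lemma~\ref{lem:serre} has cost $2n+g-1\leq(2+\varepsilon)n$. Proposition~\ref{prop:upper} gives $\mu_q(n)\leq(2+\varepsilon)n$, and Theorem~\ref{thm:near} applies.
\end{proof}

\begin{corollary}\label{cor:maximal}
Let $q\geq q_0$ be a square, and suppose that some curve of genus $g\geq1$ has $q+1+2g\sqrt q$ rational points. Then $\mu_q(n)=\mus_q(n)=2n+g-1$ whenever
\[
q+2+(g-1)(2\sqrt q-1)<2n\leq q+2+g(2\sqrt q-1).
\]
\end{corollary}
\begin{proof}
The second inequality says that the given curve has at least $2n+g-1$ rational points. So its cost is $2n+g-1$. Suppose that a curve of genus $g'$ has a smaller cost $2n+g'-1+e$, so that $g'+e\leq g-1$. By \eqref{eq:rational} and the Weil bound, $2n+g'-1-2e\leq q+1+2g'\sqrt q$. Hence
\[
2n\leq q+2+g'(2\sqrt q-1)+2e\leq q+2+(g-1)(2\sqrt q-1),
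\]
contrary to the first inequality. Now apply Theorem~\ref{thm:main}.
\end{proof}

\end{document}
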